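\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Fc}{\mathscr{F}}
\newcommand{\Hc}{\mathscr{H}}
\newcommand{\Oc}{\mathscr{O}}
\newcommand{\Uc}{\mathscr{U}}
\newcommand{\Xc}{\mathscr{X}}
\newcommand{\Gal}{\mathrm{Gal}}

\title{Dense orbits for rational maps with non-resonant dynamical degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $f$ be a dominant rational self-map of a projective variety over an algebraically closed field of characteristic zero. We prove the Zariski dense orbit conjecture for $f$ unless its dynamical degrees $d_p$ satisfy one of finitely many explicit multiplicative relations. This settles the conjecture in dimension two, in dimension three except when $d_1=d_2=d_3$, and in every dimension for maps with dominant topological degree. We also show that, outside an exceptional set, the ratios $d_p/d_{p-1}$ of a periodic subvariety are close to a subfamily of those of $f$.
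\end{abstract}

\noindent
{\bf Classification AMS 2020:} 37P55, 37F80, 14E05, 32H50

\noindent
{\bf Keywords:} rational self-map, dynamical degree, Zariski dense orbit, exceptional set, Hilbert irreducibility.

\section{Introduction} \label{s:intro}

Let $X$ be a smooth irreducible projective variety of dimension $k\geq 1$ over an algebraically closed field $\K$ of characteristic zero, for instance $\overline\Q$. Let $f:X\dashrightarrow X$ be a dominant rational map with indeterminacy set $I$. The {\it orbit} of a point $x\in X(\K)$ is the sequence $(f^n(x))_{n\geq 0}$; we speak of it only when it never enters $I$. A {\it first integral} of $f$ is a non-constant rational function $\varphi$ such that $\varphi\circ f=\varphi$.

A map with a first integral has no Zariski dense orbit. The {\it Zariski dense orbit conjecture} asserts the converse. It grew out of a conjecture of Zhang \cite{Zhang}, see \cite{ABR,MS}, and Amerik-Campana proved it for uncountable $\K$ \cite{AC}. Over a countable field, the difficulty is that countably many invariant subvarieties might cover $X(\K)$.

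Denote by $d_0=1,d_1,\ldots,d_k$ the dynamical degrees of $f$, whose definition is recalled in Section \ref{s:divisors}. The last one is the topological degree, also written $d_t$. The {\it multipliers} of $f$ are the ratios
$$\lambda_p=\lambda_p(f):=d_p/d_{p-1},\qquad 1\leq p\leq k.$$
They satisfy $\lambda_1\geq\cdots\geq\lambda_k>0$ and their product is $d_t$. The topological degree is {\it dominant}, that is, larger than all the other dynamical degrees, exactly when $\lambda_k>1$.

We call {\it resonance} of $f$ a set $S$ of at least two indices such that $\prod_{i\in S}\lambda_i=1$, where we require $S\subset\{2,\ldots,k-1\}$ if $\lambda_k<1$, and $S\subset\{2,\ldots,k\}$ otherwise. Our main result reads as follows.

\begin{theorem} \label{t:main1}
Let $f:X\dashrightarrow X$ be a dominant rational map without resonance. If $f$ has no first integral, then every dense Zariski open subset of $X$ contains a Zariski dense orbit of a point of $X(\K)$. In particular, the Zariski dense orbit conjecture holds in each of the following cases:
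\begin{enumerate}
\item[(a)] $k\leq 2$;
\item[(b)] $k=3$ and $d_1,d_2,d_3$ are not all equal;
\item[(c)] $k=4$, $d_1\neq d_3$ and $d_2,d_3,d_4$ are not all equal;
\item[(d)] $k\geq 2$ and $d_{k-1}>d_{k-2}$, for example when the topological degree is dominant;
\item[(e)] $k\geq 3$ and $d_1>d_3$.
\end{enumerate}
\end{theorem}

The map is not assumed to be regular, invertible or algebraically stable. As the open set is arbitrary, the theorem extends to singular and quasi-projective varieties by resolution of singularities. We do not prove the conjecture for resonant maps. These include the maps with $d_1=1$ in dimension at least three, and the automorphisms of hyperk\"ahler manifolds of dimension at least four.

Our starting point is a theorem of Dinh-Nguy\^en-Truong \cite{DNT}. For a map with dominant topological degree, they showed that backward orbits are equidistributed outside a proper analytic set, apart from the orbits of the indeterminacy loci. Totally invariant subvarieties are therefore rare. The closure of a forward orbit has no reason to be totally invariant. We show that it is so when the initial point is $p$-adically recurrent and one single fiber above it is a Galois orbit. Hilbert's irreducibility theorem provides such points, and we can choose them so that the orbit closure also inherits the extreme multipliers of $f$. It then remains to find a substitute for the exceptional set of \cite{DNT} when the topological degree is not dominant. This is the role of Theorem \ref{t:main2} below.

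For surfaces, Xie proved the conjecture for birational maps and for regular endomorphisms \cite{Xie15,Xie25}. In higher dimension it is known for several structured classes, such as split polynomial maps \cite{MS} and regular self-maps of semi-abelian varieties \cite{GS}. The results closest to ours hold over $\overline\Q$. They are due to Matsuzawa-Wang for maps with $d_1>d_2$ \cite{MW}, and to Matsuzawa-Xie for birational maps with $d_1>d_3$ \cite{MX}.

We borrow several ideas. The invariant $p$-adic polydiscs come from Amerik \cite{Amerik}, see also \cite{BGT,Xie25}. The computation of mixed degrees and the three-term inequality of Section \ref{s:divisors} are due to Xie \cite{Xie24}, see also \cite{MW}. The device of starting such an inequality at a point of large height on a curve is taken from \cite{MX}. The use of Hilbert's theorem to keep a specialization generic goes back to N\'eron. We also recall that Pasten related dense orbits to the irreducibility of iterated preimages, but we are unable to give a precise reference.

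\medskip

Let $E$ be a proper Zariski closed subset of $X$ containing $I$. An irreducible subvariety $Z$ is {\it periodic outside $E$} if there are irreducible subvarieties $Z_0=Z,Z_1,\ldots,Z_\ell=Z$, with $\ell\geq1$ and none of them contained in $E$, such that $f(Z_j\setminus E)$ is a dense subset of $Z_{j+1}$. Then $f^\ell$ induces a dominant rational self-map of $Z$. The {\it multipliers of $Z$} are the numbers
$$\lambda_j(Z):=\lambda_j(f^\ell_{|Z})^{1/\ell},\qquad 1\leq j\leq \dim Z.$$
They do not depend on the choice of $\ell$. Our second result holds for every dominant map.

\begin{theorem} \label{t:main2}
Let $f:X\dashrightarrow X$ be a dominant rational map and let $\epsilon>0$. There is a proper Zariski closed set $E\supset I$ with the following property. If $Z$ is periodic outside $E$ and has dimension $r\geq 1$, then there are indices $1\leq i_1<\cdots<i_r\leq k$ such that
$$\big|\log\lambda_j(Z)-\log\lambda_{i_j}\big|\leq\epsilon\qquad\text{for } 1\leq j\leq r.$$
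\end{theorem}

The set $E$ depends neither on the period nor on the degree of $Z$. When $f$ preserves a fibration, the product formula of Dinh-Nguy\^en \cite{DN} says that the relative multipliers form a subfamily of the multipliers of $f$. Theorem \ref{t:main2} shows that a general periodic subvariety behaves in this respect like a fiber, even if there is no fibration. A consequence for totally invariant subvarieties is given in Theorem \ref{t:main3}. For regular endomorphisms of $\P^k$ of degree at least two, such subvarieties were recently shown to be linear \cite{LM,MY}.

\medskip

Here is the plan of the paper. Section \ref{s:divisors} collects inequalities between divisors and a result on restricting them to subvarieties. In Section \ref{s:orbits} we construct orbits whose closures are totally invariant. Theorem \ref{t:main2} is proved in Section \ref{s:exceptional}, which does not depend on Section \ref{s:orbits}. The two parts are combined in Section \ref{s:dense}.

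\section{Rational maps and divisors} \label{s:divisors}

In this section $X$ is allowed to be singular, since the results will also be applied to subvarieties. We refer to \cite{Laz} for positivity of divisors and for Bertini's theorems.

By a {\it divisor} we mean a $\Q$-Cartier $\Q$-divisor on a projective birational model of $X$. It is taken up to $\Q$-linear equivalence and identified with its pull-backs to higher models. Intersection numbers are computed on a common smooth model. We write $A\leq B$ if a positive multiple of $B-A$ has a non-zero section. In that case $A\cdot\Theta\leq B\cdot\Theta$ for every product $\Theta$ of $k-1$ nef divisors.

We use two known inequalities for nef divisors $A,B,C$. The first is Siu's criterion \cite[Th. 2.2.15]{Laz}:
\begin{equation} \label{e:siu}
A^k>k\,A^{k-1}\cdot B\quad\Longrightarrow\quad B\leq A.
\end{equation}
The second is the reverse Khovanskii-Teissier inequality \cite{Dang,JL}. If $\Theta$ is a product of $k-u-v$ big and base point free divisors, then
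\begin{equation} \label{e:rkt}
(A^{u+v}\cdot\Theta)\,(B^u\cdot C^v\cdot\Theta)\leq c_k\,(B^u\cdot A^v\cdot\Theta)\,(A^u\cdot C^v\cdot\Theta),
\end{equation}
where $c_k$ depends only on $k$. It is usually stated without $\Theta$. Our version is trivial for $u+v=0$. For $u+v\geq1$ it follows by representing $\Theta$ by an irreducible subvariety, using Bertini's theorem.

Fix a very ample divisor $L$ on $X$. The divisor $L_n:=(f^n)^*L$, defined on a model where $f^n$ is a morphism, is big and base point free. Put
$$\delta_p(n):=L_n^p\cdot L_0^{k-p}\qquad\text{and}\qquad d_p:=\lim_{n\to\infty}\delta_p(n)^{1/n}.$$
These limits exist, are at least 1, and are birational invariants independent of $L$. The sequence $\log d_p$ is concave. See \cite{Dang,DS}. By the projection formula, adding $n$ to all the indices in a product $L_{n_1}\cdots L_{n_k}$ multiplies it by $d_t^n$.

The next three lemmas are variants of results in \cite{Xie24}. We prove them in the form that we need.

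\begin{lemma} \label{l:mixed}
For $0\leq p\leq q\leq k$ we have $(L_{2n}^p\cdot L_n^{q-p}\cdot L_0^{k-q})^{1/n}\to d_pd_q$ as $n\to\infty$.
\end{lemma}
\proof
Denote the intersection number by $\gamma_n$. We apply \eqref{e:rkt} twice, with $A=L_n$, $B=L_{2n}$, $C=L_0$ and $u=p$. The choice $\Theta=L_0^{k-q}$ gives
$$\delta_q(n)\,\delta_p(2n)\leq c_k\,\gamma_n\,\delta_p(n).$$
The choice $\Theta=L_n^{q-p}$ gives
$$d_t^n\,L^k\,\gamma_n\leq c_k\,d_t^n\,\delta_p(n)\,\delta_q(n).$$
It remains to take $n$-th roots.
\endproof

\begin{lemma} \label{l:spectrum}
Let $0<a\leq b$ be rational numbers and let $M_n:=a^nL_0+b^{-n}L_{2n}$. Arrange the $k$ numbers $\max(a/\lambda_j,\lambda_j/b)$ as $\sigma_1\geq\cdots\geq\sigma_k$. Then for $1\leq i\leq k$
$$\lim_{n\to\infty}\Big(\frac{M_n^i\cdot L_n^{k-i}}{M_n^{i-1}\cdot L_n^{k-i+1}}\Big)^{1/n}=\sigma_i.$$
\end{lemma}
\proof
Expand $M_n^i$ and apply Lemma \ref{l:mixed}. For $0\leq i\leq k$, the $n$-th root of $M_n^i\cdot L_n^{k-i}$ tends to
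$$\max_{p+s=i}b^{-p}a^s\,d_p\,d_{k-s}=d_t\max_{p+s=i}\ \prod_{j\leq p}\frac{\lambda_j}{b}\prod_{j>k-s}\frac{a}{\lambda_j}.$$
Each product involves $i$ distinct indices, so it is at most $\sigma_1\cdots\sigma_i$. There is an integer $j_0$ such that $\max(a/\lambda_j,\lambda_j/b)$ equals $\lambda_j/b$ for $j\leq j_0$ and equals $a/\lambda_j$ for $j>j_0$. This sequence is non-increasing in the first range and non-decreasing in the second. Its $i$ largest terms can thus be taken as an initial segment of the first range together with a final segment of the second. Hence the limit is $d_t\sigma_1\cdots\sigma_i$, which gives the result.
\endproof

Observe that the number of indices $i$ with $\sigma_i<1$ is the number of multipliers in the open interval $(a,b)$. Multipliers are always counted with repetition.

\begin{lemma} \label{l:gap}
Let $b>0$ be rational. For all large $n$ the following hold.
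\begin{enumerate}
\item[(i)] If $b>\lambda_1$, then $L_n\leq b^nL_0$.
\item[(ii)] If $b<\lambda_k$, then $b^nL_0\leq L_n$.
\item[(iii)] If $b$ is not a multiplier, then $5L_n\leq b^nL_0+b^{-n}L_{2n}$.
\end{enumerate}
\end{lemma}
\proof
Write each inequality as $B\leq A$. By \eqref{e:siu} it suffices that $A^k/(A^{k-1}\cdot B)$ tends to infinity. The $n$-th root of this ratio tends to $b/\lambda_1$ in (i) and to $\lambda_k/b$ in (ii). In (iii) it tends to $\min_j\max(b/\lambda_j,\lambda_j/b)$, by Lemma \ref{l:spectrum} with $a=b$. All three limits exceed 1.
\endproof

An inequality $B\leq A$ restricts to every subvariety which is not contained in a fixed proper closed set. The following proposition extends this fact to inequalities that hold only on general complete intersections. It is what will allow us to count multipliers with their repetitions.

\begin{proposition} \label{p:restriction}
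Let $X'$ be a smooth irreducible projective variety of dimension $k$. Let $H$ be a big and base point free line bundle and $M$ a nef $\Q$-divisor on $X'$. Assume that for some $0\leq m<k$
$$M^{k-m}\cdot H^m>(k-m)\,M^{k-m-1}\cdot H^{m+1}.$$
Then there is a proper closed set $E'\subset X'$ with the following property. Let $Y$ be a smooth irreducible projective variety of dimension $r>m$, let $\phi:Y\to X'$ be a morphism with $\phi(Y)\not\subset E'$, and let $P$ be a nef divisor on $Y$. Then
$$\phi^*(M-H)\cdot(\phi^*H)^m\cdot P^{r-m-1}\geq0.$$
\end{proposition}
\proof
Consider the affine space $T:=H^0(X',H)^m$ and the incidence variety
$$\Fc:=\big\{(x,s)\in X'\times T:\ s_1(x)=\cdots=s_m(x)=0\big\}.$$
Since $H$ is base point free, $\Fc$ is a vector bundle of rank $\dim T-m$ over $X'$. Since $H$ is big and $m<k$, Bertini's theorem shows that the generic fiber of $\Fc\to T$ is smooth and geometrically irreducible of dimension $k-m$. By \eqref{e:siu}, a positive multiple of $M-H$ has a non-zero section on this fiber. Clearing denominators in $\K[T]$, we get a non-zero section $\sigma$ of its pull-back to $\Fc$.

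Let $E'$ be the set of $x\in X'$ such that $\sigma$ vanishes on the whole fiber $\Fc_x$. Its complement is the projection of the non-empty open set $\{\sigma\neq0\}$. So $E'$ is closed and proper.

Take $\phi$ as in the statement. The bundle $\phi^*\Fc$ is irreducible of dimension $r+\dim T-m$, and $\sigma$ does not vanish identically on it. For general $s\in T$, its fiber $Y_s\subset Y$ over $s$ is empty or of pure dimension $r-m$, and it represents $(\phi^*H)^m$. The zero set of $\sigma$ in $Y_s$ has dimension at most $r-m-1$. Therefore a positive multiple of $\phi^*(M-H)\cdot(\phi^*H)^m$ is represented by an effective cycle. Its product with $P^{r-m-1}$ is non-negative.
\endproof

\section{Construction of good orbits} \label{s:orbits}

From now on $X$ is smooth again. In this section $\K$ is the algebraic closure of a finitely generated extension of $\Q$. Our aim is to produce orbits whose closures retain the topological degree and the extreme multipliers of $f$.

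Consider an iterate $g=f^N$. Let $\Gamma$ be the closure of its graph, with projections $\pi_1,\pi_2:\Gamma\to X$. Let $\Sigma\subset\Gamma$ be the set of points which lie over the indeterminacy set of $g$ or at which $\pi_2$ is not \'etale. Put
$$V:=X\setminus\pi_2(\Sigma)\qquad\text{and}\qquad W:=\pi_1(\pi_2^{-1}(V)).$$
These are dense open sets, $W$ consists of all points where $g$ is regular with value in $V$, and $g:W\to V$ is a finite \'etale covering of degree $d_t^N$. We say that an irreducible subvariety $Z$ is {\it totally invariant by $g$} if it meets $V$ and the preimage of $Z\cap V$ in $W$ is $Z\cap W$. The topological degree of $g_{|Z}$ is then $d_t^N$.

\begin{proposition} \label{p:orbits}
Assume that no iterate of $f$ is the identity. Let $E\supset I$ be a proper closed set and let $\epsilon>0$. There are an integer $N\geq1$ and a Zariski dense set of points $x\in X(\K)$ with the following properties. The orbit of $x$ avoids $E$, and the closure $Z$ of its orbit under $g:=f^N$ satisfies:
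\begin{enumerate}
\item[(1)] $Z$ is irreducible, has dimension $r\geq1$ and is periodic outside $E$;
\item[(2)] $Z$ is totally invariant by $g$;
\item[(3)] $\lambda_1(Z)\geq e^{-\epsilon}\lambda_1$, and if $\lambda_k<1$ then $\lambda_r(Z)\leq e^{\epsilon}\lambda_k$.
\end{enumerate}
\end{proposition}

We begin by fixing a height. If $\K=\overline\Q$, we use the absolute logarithmic height on $\P^k(\K)$. Otherwise $\K$ is the algebraic closure of a rational function field $K_0(u)$, and we use the height of this function field. Choose a finite morphism $\rho:X\to\P^k$ with $\rho^*\Oc(1)=L$, and let $h(x)\geq0$ be the height of $\rho(x)$. We need two standard facts, valid in both cases \cite[Ch. 4]{Lang}.
\begin{enumerate}
\item[(H1)] The height attached to an effective divisor is bounded from below outside its support. So an inequality $\sum c_jL_j\geq0$ implies that $\sum c_j\,h\circ f^j$ is bounded from below on a dense open set.
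\item[(H2)] Let $A,B$ be divisors on a smooth irreducible projective curve, with $\deg B>0$. Then $h_A/h_B\to\deg A/\deg B$ as $h_B\to\infty$.
\end{enumerate}

Next we choose rational numbers $a,b$ which are not multipliers, with
$$\max(1,e^{-\epsilon}\lambda_1)<b<\lambda_1\quad\text{if }\lambda_1>1,\qquad\quad \lambda_k<a<\min(1,e^\epsilon\lambda_k)\quad\text{if }\lambda_k<1.$$
When one of these numbers is not defined, every condition involving it is to be ignored. This is harmless for $b$, because $\lambda_1(Z)\geq1$ always holds.

Fix $n$ so large that Lemma \ref{l:gap}(iii) holds for $a$ and for $b$, and that
\begin{equation} \label{e:start}
\delta_1(n)/\delta_0(n)>b^n,\qquad \delta_{k-1}(n)/\delta_k(n)>a^{-n}.
\end{equation}
By (H1) there are a dense affine open set $U\subset X\setminus E$ and a constant $c_0>0$ such that $f$ is \'etale on $U$, the maps $f^n$ and $f^{2n}$ are regular on $U$, and
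\begin{equation} \label{e:height}
c^n h(y)+c^{-n}h(f^{2n}(y))\geq5h(f^n(y))-c_0\qquad\text{for } y\in U(\K),\ c\in\{a,b\}.
\end{equation}

The following lemma is essentially contained in \cite{Amerik,BGT,Xie25}.

\begin{lemma} \label{l:padic}
There are a prime $p$, an embedding $\K\subset\overline\Q_p$, and a finitely generated field of definition $K$ of $X,f,\rho,U$ with algebraic closure $\K$, such that $K$ is dense in a finite extension $F$ of $\Q_p$. Moreover, there are a non-empty $p$-adic open set $\D\subset U(F)$ and a positive multiple $N$ of $n$ such that:
\begin{enumerate}
\item[(i)] the $f$-orbit of each point of $\D$ stays in $U$, and $g:=f^N$ maps $\D$ bijectively to itself;
\item[(ii)] for $x\in\D$ and for every Zariski closed subset $Y$ of $X$ over $\overline\Q_p$, the set of $j\in\Z$ with $(g_{|\D})^j(x)\in Y$ is finite or equal to $\Z$.
\end{enumerate}
\end{lemma}
\proof
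Choose a finitely generated field of definition $K_1$ with algebraic closure $\K$. Over a suitable finitely generated subring $R$ of $K_1$, the variety $X$ extends to a smooth projective scheme $\Xc$ with geometrically irreducible fibers. We can arrange that $U$ extends to an affine open subscheme $\Uc$ meeting every fiber, and that $f$ extends to an \'etale morphism $\Uc\to\Xc$. By Cassels' theorem \cite{Cassels}, for some prime $p\geq3$ there is an embedding $K_1\subset\Q_p$ sending $R$ into $\Z_p$. Extend it to $\K$.

We now use Hrushovski's theorem \cite{Hru,Var}: an irreducible self-correspondence of a geometrically irreducible variety over $\F_p$, with both projections dominant, meets the graph of every large power of the Frobenius map. We apply it to the graph of $f$ over the special fiber of $\Uc$. This gives a point $\bar y\in\Uc(\overline\F_p)$ whose image by $f$ is one of its Galois conjugates. So $\bar y$ is periodic and its orbit stays in $\Uc$. Let $\F_q$ be a field of definition of $\bar y$ and let $\zeta$ be a primitive root of unity of order $q-1$. Put $K:=K_1(\zeta)$ and $F:=\Q_p(\zeta)$, and let $O$ be the ring of integers of $F$.

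Let $\D$ be the set of points of $\Uc(O)$ which reduce to $\bar y$. Local parameters at $\bar y$, divided by $p$, identify $\D$ with $O^k$. In these coordinates $z$, regular functions on $U$ become power series whose coefficients tend to 0. The first return map of $f$ to $\D$ is given by such series with coefficients in $O$. As $f$ is \'etale, this map is an invertible affine map modulo $p$. Hence, for a suitable multiple $N$ of $n$, the map $g=f^N$ preserves $\D$ and $g(z)\equiv z$ modulo $p$ as power series.

Under this congruence, Poonen's theorem \cite{Poonen} gives power series $G(z,t)$, with coefficients in $O$ tending to 0, such that $G(z,j)=g^j(z)$ for all integers $j\geq0$. By density, $G(G(z,s),t)=G(z,s+t)$ for $s,t\in\Z_p$. So $g$ is bijective on $\D$, with $j$-th iterate $G(\cdot,j)$ for every $j\in\Z$. This proves (i). If $\varphi$ is a regular function on $U$ over $\overline\Q_p$, Strassman's theorem says that $t\mapsto\varphi(G(x,t))$ vanishes identically or has finitely many zeros in $\Z_p$. This proves (ii).
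\endproof

Let $x\in\D$ be algebraic over $K$. It has a two-sided orbit $(x_j)_{j\in\Z}$ in $U$, defined by $x_{mN+i}:=f^i((g_{|\D})^m(x))$ for $m\in\Z$ and $0\leq i<N$. All these points belong to $U(\K)$, since $f$ has finite fibers on $U$.

Let $Z$ be the closure of $\{x_{mN}:m\geq0\}$. It is defined over $K(x)$. By Lemma \ref{l:padic}(ii), it contains $x_{mN}$ for all $m\in\Z$, and a proper closed subset of $Z$ contains $x_{mN}$ for only finitely many $m$. In particular $Z$ is irreducible. The closures of the sets $\{x_{mN+i}:m\in\Z\}$, $0\leq i\leq N$, show that $Z$ is periodic outside $E$. If $g(x)\neq x$, then $r:=\dim Z\geq1$.

The next two lemmas reduce properties (2) and (3) to finitely many conditions on $x$.

\begin{lemma} \label{l:total}
Assume that $x\in V$ and that $\Gal(\K/K(x))$ acts transitively on the fiber of $g:W\to V$ over $x$. Then $Z$ is totally invariant by $g$.
\end{lemma}
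\proof
We first show that $Z$ is smooth at $x$. There is $m\geq0$ such that $Z$ is smooth at $g^m(x)$. The map $g^m$ is \'etale at $x$. So near $x$ the preimage of $Z$ by $g^m$ is smooth of dimension $r$. This preimage contains $Z$, and hence coincides with $Z$ near $x$.

The fiber over $x$ contains the point $x_{-N}$, which lies in $Z$. As $Z$ is defined over $K(x)$, it contains the whole fiber.

Let $Z'$ be the preimage of $Z\cap V$ in $W$. It is finite and \'etale over $Z\cap V$. So it has pure dimension $r$, it is smooth along the fiber over $x$, and each of its irreducible components meets this fiber. Now $Z\cap W$ is one of these components, and it contains the fiber. Two distinct components cannot meet at a smooth point. Therefore $Z'=Z\cap W$.
\endproof

\begin{lemma} \label{l:extreme}
Assume that $g(x)\neq x$ and that
\begin{equation} \label{e:initial}
h(x)\geq c_0,\qquad h(x_n)\geq b^nh(x),\qquad h(x_{-n})\geq a^{-n}h(x).
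\end{equation}
Then $\lambda_1(Z)\geq b$ and $\lambda_r(Z)\leq a$.
\end{lemma}
\proof
For $j\geq 0$, let $u_j$ denote either $b^{-jn}h(x_{jn})$ or $a^{jn}h(x_{-jn})$. Since $b>1$ and $a<1$, in both cases \eqref{e:height} gives
$$u_{j+1}\geq5u_j-u_{j-1}-c_0\qquad\text{for } j\geq1.$$
We have $u_1\geq u_0\geq c_0$. By induction the sequence $(u_j)$ is non-decreasing. Thus
\begin{equation} \label{e:growth}
h(x_{jn})\geq c_0b^{jn}\qquad\text{and}\qquad h(x_{-jn})\geq c_0a^{-jn}\qquad\text{for } j\geq0.
\end{equation}

Suppose that $\lambda_1(Z)<b$. Choose a rational $b'$ with $1\leq\lambda_1(Z)<b'<b$. Apply Lemma \ref{l:gap}(i) and (H1) to $g_{|Z}$. We get a positive multiple $m$ of $N$ and a constant $c'$ such that
$$h\circ f^m\leq (b')^mh+c'$$
outside a proper closed subset of $Z$. This subset contains $x_{jm}$ for only finitely many $j$. Hence $h(x_{jm})=O((b')^{jm})$ as $j\to+\infty$, which contradicts \eqref{e:growth}.

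Suppose that $\lambda_r(Z)>a$. Choose a rational $a'$ with $a<a'<\min(1,\lambda_r(Z))$. In the same way, Lemma \ref{l:gap}(ii) gives $(a')^mh\leq h\circ f^m+c'$ outside a proper closed subset of $Z$. Applying this at the points $x_{-jm}$ for large $j$, we get $h(x_{-jm})=O((a')^{-jm})$. This again contradicts \eqref{e:growth}.
\endproof

\noindent
{\bf End of the proof of Proposition \ref{p:orbits}.}
Let $Y$ be a proper closed subset of $X$. We look for a point $x\notin Y$ satisfying the hypotheses of the last two lemmas. After enlarging $Y$, we may assume that it is defined over $K$ and contains $X\setminus V$ and the fixed points of $g$.

Let $X'$ be a smooth model of $X$ over $K$ on which $f^{N-n}$, $f^N$ and $f^{N+n}$ are morphisms. Let $\psi:X'\to\P^k$ be the morphism induced by $\rho\circ g$. Choose a dense Zariski open set $\Omega\subset\P^k\setminus\rho(Y)$ such that $\rho$ is \'etale over $\Omega$ and $X'\to X$ identifies $\psi^{-1}(\Omega)$ with an open subset of $W$. By the inverse function theorem, $\rho(\D)$ contains a non-empty $p$-adic open subset $\Omega'$ of $\Omega(F)$.

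The lines over $F$ which meet $\Omega'$ form a non-empty $p$-adic open subset of the Grassmannian, and $K$ is dense in $F$. So we can choose such a line $\Delta$ which is defined over $K$ and general in the Zariski sense. By Bertini's theorem, $C:=\psi^{-1}(\Delta)$ is a smooth geometrically irreducible curve of class $L_N^{k-1}$. The projection formula gives
\begin{equation} \label{e:degrees}
\frac{L_{N+n}\cdot C}{L_N\cdot C}=\frac{\delta_1(n)}{\delta_0(n)}\qquad\text{and}\qquad\frac{L_{N-n}\cdot C}{L_N\cdot C}=\frac{\delta_{k-1}(n)}{\delta_k(n)}.
\end{equation}

We claim that there are points $t\in\Delta(K)\cap\Omega'$ of arbitrarily large height such that $\Gal(\K/K)$ acts transitively on $\psi^{-1}(t)$. We use Hilbert's irreducibility theorem in the following form \cite[Ch. 9]{Lang}: a geometrically irreducible covering of the line over a finitely generated extension of $\Q$ has an irreducible fiber over infinitely many rational integers.

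Fix an affine coordinate on $\Delta$ over $K$. Take $w\in K$ and $s\geq0$ with $w+p^s\Z\subset\Omega'$. Hilbert's theorem, applied in the coordinate $(t-w)/p^s$, gives infinitely many $t\in w+p^s\Z$ with irreducible fiber. If $\K=\overline\Q$, their heights are unbounded. In the function field case, they all have the height of $w$. We then first replace $w$ by $w+v^j$, where $v\in K$ has positive height, $|v|_p<1$ and $j$ is large. This proves the claim.

For such a $t$, choose $x\in\D$ with $\rho(x)=t$. This point is algebraic over $K$ and lies outside $Y$. The fiber of $g:W\to V$ over $x$ is contained in $\psi^{-1}(t)$. An element of $\Gal(\K/K)$ which sends one point of this fiber to another fixes $x$. So Lemma \ref{l:total} applies.

Finally, $x_{-N}$ is a point of $C$. Its heights with respect to $L_{N-n}$, $L_N$ and $L_{N+n}$ are $h(x_{-n})$, $h(x)$ and $h(x_n)$, and $h(x)$ is the height of $t$. When this height is large enough, (H2), \eqref{e:degrees} and \eqref{e:start} imply \eqref{e:initial}. So Lemma \ref{l:extreme} applies as well.
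\hfill $\square$

\section{Exceptional set for periodic subvarieties} \label{s:exceptional}

We now prove Theorem \ref{t:main2}, over any algebraically closed field of characteristic zero. The main step is the following count.

\begin{proposition} \label{p:count}
Let $0<a<b$ be rational numbers which are not multipliers of $f$, and let $m$ be the number of multipliers of $f$ in $(a,b)$. There is a proper closed set $E\supset I$ such that every subvariety which is periodic outside $E$ has at most $m$ multipliers in $(a,b)$.
\end{proposition}

The set $E$ will be defined by one iterate of $f$, whereas the multipliers of a subvariety involve all iterates. The three-term inequality of Lemma \ref{l:gap} links the two time scales.

\proof
We may assume that $m<k$. With the notation of Lemma \ref{l:spectrum}, we have $\sigma_{k-m}>1$. So we can fix $n$ such that Lemma \ref{l:gap}(iii) holds for $a$ and for $b$, and such that
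$$M:=a^nL_0+b^{-n}L_{2n}\qquad\text{and}\qquad H:=L_n$$
satisfy the hypothesis of Proposition \ref{p:restriction}. Here we work on a smooth model $X'$ where $f^n$ and $f^{2n}$ are morphisms. Choose effective divisors on $X'$ which realize the two inequalities of Lemma \ref{l:gap}(iii). Let $E$ be the union of $I$ with the images in $X$ of their supports, of the exceptional locus of $X'\to X$, and of the set $E'$ given by Proposition \ref{p:restriction}.

Let $Z$ be periodic outside $E$, with period $\ell$ and dimension $r$. We may assume that $r>m$. Let $J\geq2$ be a multiple of $\ell$. For $0\leq j\leq 2J$, let $H_j$ be the pull-back of $L$ by $f^{jn}:Z\dashrightarrow X$. For $1\leq j<2J$, the map $f^{(j-1)n}$ lifts to a map $\phi_j:Z\dashrightarrow X'$. We work on a smooth model of $Z$ where all these maps are morphisms. The pull-backs of $L_0,L_n,L_{2n}$ by $\phi_j$ are $H_{j-1},H_j,H_{j+1}$. Define
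$$P:=a^{Jn}H_0+b^{-Jn}H_{2J},\qquad\Theta:=H_J^m\cdot P^{r-m-1},\qquad t_j:=H_j\cdot\Theta\geq0.$$

The image of $\phi_j$ is not contained in the supports of the two effective divisors. Hence, for $c\in\{a,b\}$, the numbers $u_j:=c^{-jn}t_j$ satisfy
$$5u_j\leq u_{j-1}+u_{j+1}\qquad\text{for } 0<j<2J.$$
Summing over the integers $j$ strictly between $j_1$ and $j_2$, we get $3\sum_{j_1<j<j_2}u_j\leq u_{j_1}+u_{j_2}$. We use this with $c=a$ and $(j_1,j_2)=(0,J)$, and then with $c=b$ and $(j_1,j_2)=(J,2J)$. Keeping one term of each sum gives
\begin{equation} \label{e:long}
3a^nt_{J-1}\leq t_J+a^{Jn}t_0\qquad\text{and}\qquad3b^{-n}t_{J+1}\leq t_J+b^{-Jn}t_{2J}.
\end{equation}
On the other hand, Proposition \ref{p:restriction} applied to $\phi_J$ gives
\begin{equation} \label{e:short}
t_J\leq a^nt_{J-1}+b^{-n}t_{J+1}.
\end{equation}

From \eqref{e:long} and \eqref{e:short} we get $3t_J\leq2t_J+P\cdot\Theta$, that is,
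$$P^{r-m-1}\cdot H_J^{m+1}\leq P^{r-m}\cdot H_J^m.$$
This holds for all multiples $J\geq2$ of $\ell$. Let $J$ tend to infinity, and apply Lemma \ref{l:spectrum} to $f^\ell_{|Z}$ with the numbers $a^\ell,b^\ell$ and the index $i=r-m$. It shows that at least $r-m$ of the numbers $\max(a/\lambda_j(Z),\lambda_j(Z)/b)$ are larger than or equal to 1. So at most $m$ multipliers of $Z$ belong to $(a,b)$.
\endproof

\noindent
{\bf End of the proof of Theorem \ref{t:main2}.}
Fix rational numbers $0<\alpha<\lambda_k$ and $\beta>\lambda_1$. By Lemma \ref{l:gap}, there is $n$ such that $\alpha^nL_0\leq L_n\leq\beta^nL_0$. As in the last proof, there is a proper closed set $E_0\supset I$ such that these inequalities pull back, by all iterates of $f$, to any $Z$ which is periodic outside $E_0$. With the notation above, this gives $\alpha^{Jn}H_0\leq H_J\leq\beta^{Jn}H_0$ for every $J$. Intersect the first inequality with $H_J^{r-1}$ and the second with $H_0^{r-1}$, and let $J$ tend to infinity along multiples of the period. We get $\lambda_r(Z)\geq\alpha$ and $\lambda_1(Z)\leq\beta$.

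Around each distinct value $\lambda$ among the multipliers of $f$, choose an open interval with rational endpoints contained in $[e^{-\epsilon}\lambda,e^\epsilon\lambda]$. We take these intervals with disjoint closures. Cover the rest of $[\alpha,\beta]$ by finitely many open intervals with positive rational endpoints whose closures contain no multiplier of $f$. Let $E$ be the union of $E_0$ and of the sets given by Proposition \ref{p:count} for all these intervals.

Let $Z$ be periodic outside $E$. It has no multiplier in the intervals of the second kind. So all its multipliers lie in intervals of the first kind, and each such interval contains at most as many multipliers of $Z$ as of $f$. Matching them in decreasing order gives the indices $i_1<\cdots<i_r$.
\hfill $\square$

\section{Dense orbits and totally invariant subvarieties} \label{s:dense}

In this section we prove Theorem \ref{t:main1}, and then draw a further consequence of Theorem \ref{t:main2}. Orbit closures of codimension one are handled by the following result of Cantat \cite{Cantat}, see also \cite{BMT}. We include a proof adapted to our definition of total invariance.

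\begin{proposition} \label{p:cantat}
If infinitely many irreducible hypersurfaces are totally invariant by an iterate $g=f^N$, then $f$ has a first integral.
\end{proposition}
\proof
Denote these hypersurfaces by $Z_i$, and let $h_i$ be local equations for them. Let $\Hc$ be the space of rational 1-forms $\eta$ for which there are constants $c_i$, almost all zero, such that $\eta-\sum c_i\,dh_i/h_i$ is locally regular. The obstruction to finding such a form with given $c_i$ is the class of $\sum c_iZ_i$ in the finite dimensional space $H^1(X,\Omega_X^1)$. So $\Hc$ has infinite dimension.

Let $\eta\in\Hc$ and let $D$ be a prime divisor of $X$. The map $g$ is regular at the generic point of $D$. There, $g^*\eta$ is the sum of $\sum c_i\,d(h_i\circ g)/(h_i\circ g)$ and of a regular form. Hence $g^*\eta-\eta$ has at most a simple pole along $D$. If $D$ meets $W$, total invariance shows that $h_i\circ g$ and $h_i$ have the same order along $D$ for every $i$. In that case $g^*\eta-\eta$ has no pole along $D$.

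Therefore $\eta\mapsto g^*\eta-\eta$ sends $\Hc$ to the finite dimensional space $H^0(X,\Omega_X^1(B))$, where $B$ is the sum of the prime divisors contained in $X\setminus W$. Its kernel has infinite dimension. Choose in the kernel a maximal family $\eta_1,\ldots,\eta_s$ which is linearly independent over $\K(X)$, and a form $\eta$ outside its $\K$-linear span. Write $\eta=\sum\varphi_j\eta_j$. The functions $\varphi_j$ are invariant by $g$, and one of them, say $\varphi$, is not constant. The elementary symmetric functions of $\varphi,\varphi\circ f,\ldots,\varphi\circ f^{N-1}$ are invariant by $f$ and are not all constant.
\endproof

\noindent
{\bf End of the proof of Theorem \ref{t:main1}.}
The variety, the map and the given open set are defined over a finitely generated subfield of $\K$. Dynamical degrees and Zariski density are preserved by extension of the algebraically closed base field. So we may assume that $\K$ is the algebraic closure of this subfield. No iterate of $f$ is the identity, since otherwise symmetric functions as above would give a first integral.

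Choose $\epsilon>0$ such that each of the finitely many numbers
\begin{equation} \label{e:epsilon}
\log\lambda_i-\log\lambda_j\qquad\text{and}\qquad\sum_{i\in S}\log\lambda_i,\quad S\subset\{1,\ldots,k\},
\end{equation}
is zero or has absolute value larger than $2k\epsilon$. Let $E$ be given by Theorem \ref{t:main2}, enlarged so as to contain the complement of the given open set. Let $N$, $x$ and $Z$ be as in Proposition \ref{p:orbits}, and let $i_1<\cdots<i_r$ be the indices attached to $Z$ by Theorem \ref{t:main2}.

By property (3) we have $\log\lambda_{i_1}\geq\log\lambda_1-2\epsilon$. So $\lambda_{i_1}=\lambda_1$, and we may take $i_1=1$. If $\lambda_k<1$, we get in the same way $\lambda_{i_r}=\lambda_k$. In that case $r\geq2$, because $\lambda_k<1\leq\lambda_1$, and we may also take $i_r=k$.

Let $S$ be the complement of $\{i_1,\ldots,i_r\}$. By property (2), the product of the multipliers of $Z$ is $d_t$. This is also the product of the multipliers of $f$. Hence
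$$\Big|\sum_{i\in S}\log\lambda_i\Big|=\Big|\sum_{j=1}^r\big(\log\lambda_j(Z)-\log\lambda_{i_j}\big)\Big|\leq k\epsilon.$$
By the choice of $\epsilon$, we have $\prod_{i\in S}\lambda_i=1$. Since $f$ has no resonance, $S$ has at most one element. In other words, $Z$ is $X$ or a hypersurface.

The points $x$ form a Zariski dense set, and $N$ does not depend on $x$. If $Z$ were always a hypersurface, infinitely many hypersurfaces would be totally invariant by $f^N$. Proposition \ref{p:cantat} would then give a first integral. So $Z=X$ for some $x$, and the orbit of this point is dense and avoids $E$.

It remains to check that there is no resonance in cases (a)--(e). Case (a) is clear. If $\lambda_k\geq1$, a resonance forces $\lambda_{k-1}=\lambda_k=1$, that is, $d_{k-2}=d_{k-1}=d_k$. This is excluded in (b), (c) and (d). If $\lambda_k<1$, a resonance is contained in $\{2,\ldots,k-1\}$. This is impossible for $k=3$. For $k=4$ it means that $d_1=d_3$. In case (d) it is impossible because $\lambda_2\geq\cdots\geq\lambda_{k-1}>1$. Finally, in case (e) we have $\lambda_2\lambda_3<1$ and hence $\lambda_3<1$. So every product of at least two of $\lambda_2,\ldots,\lambda_k$ is at most $\lambda_2\lambda_3<1$.
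\hfill $\square$

\begin{remark} \rm
Suppose that $f$ has no resonance and no multiplier equal to 1, as happens when the topological degree is dominant. Then no iterate of $f$ is the identity, and the set $S$ above is empty. So a dense orbit exists without any hypothesis on first integrals. If $X$ and $f$ are defined over a number field, it follows that the rational points of $X$ over some finite extension are Zariski dense.

For an arbitrary map without first integral, the proof gives an orbit which is either dense or whose closure has codimension equal to the cardinality of a resonance.
\end{remark}

We end with an analogue of the exceptional set of \cite{DNT} which does not require the topological degree to be dominant. For birational maps it describes all the orbits that stay in a suitable open set.

\begin{theorem} \label{t:main3}
Assume that $\prod_{i\in S}\lambda_i\neq1$ for every non-empty proper subset $S$ of $\{1,\ldots,k\}$. There is a proper closed set $E\supset I$ with the following properties. If $Z$ is periodic outside $E$ with period $\ell$ and $0<\dim Z<k$, then the topological degree of $f^\ell_{|Z}$ differs from $d_t^\ell$. If $f$ is birational, then every orbit contained in $X\setminus E$ is finite or Zariski dense.
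\end{theorem}
\proof
Choose $\epsilon$ as for \eqref{e:epsilon}, and let $E$ be given by Theorem \ref{t:main2}. Suppose that $f^\ell_{|Z}$ has topological degree $d_t^\ell$. The computation above gives $\prod_{i\in S}\lambda_i=1$ for the complement $S$ of $\{i_1,\ldots,i_r\}$. This contradicts the hypothesis.

When $f$ is birational, enlarge $E$ so that $f$ is an open immersion on $X\setminus E$. Then $f^\ell_{|Z}$ is birational for every $Z$ which is periodic outside $E$. By the first part, such a $Z$ is a point or is equal to $X$.

Let $Y$ be the closure of an infinite orbit contained in $X\setminus E$, and let $r\geq1$ be its dimension. No irreducible component of $Y$ is contained in $E$. Moreover, $Y$ is the union of the initial point and of the closures of the images of its components. So every component of dimension $r$ is the closure of the image of a component of dimension $r$. These components are therefore permuted by $f$, and they are periodic outside $E$. We conclude that $Y=X$.
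\endproof

\end{document}
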